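\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Analytic singular sets and optimal regularity for the arrival time equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the arrival time of a mean convex domain in $\RR^{n+1}$, in every dimension and through all singularities. We prove that its critical set is the disjoint union of finitely many closed real analytic submanifolds of dimension $n-1$ and a compact set of Hausdorff dimension at most $n-2$. A similar alternative holds in each cylindrical stratum. As a consequence, the critical set of any $C^2$ arrival time is real analytic, and the arrival time is then automatically better than $C^2$. Along a critical manifold of codimension two it is $C^{3,\alpha}$ for all $\alpha<1$, and curvature creates an obstruction at order $4$. In $\RR^3$ this obstruction is always present: an arrival time with a cylindrical singularity is never $C^4$.

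The proof complexifies the flow along the axis of the singularity and constructs a holomorphic obstruction function, whose order of vanishing decides whether the flow collapses.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\RR^{n+1}$ be a bounded connected domain with smooth, strictly mean convex boundary. Under mean curvature flow the boundary moves inward and sweeps out $\Omega$. The time $U(x)$ at which it reaches $x$ is the \emph{arrival time}. By Evans--Spruck \cite{es} and Chen--Giga--Goto \cite{cgg}, it is the unique viscosity solution of
\begin{equation}\label{eq:arrival}
|DU|\,\mathrm{div}\Big(\frac{DU}{|DU|}\Big)=-1\ \text{ in }\Omega,\qquad U=0\ \text{ on }\partial\Omega .
\end{equation}
The sets $K_t=\{U\ge t\}$ and their boundaries $M_t$ continue the flow past its singularities. The singular set $\cS$ of the flow is the critical set of $U$, which is also where \eqref{eq:arrival} degenerates. The regularity of $U$ and the structure of $\cS$ are therefore closely tied.

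\subsection{Regularity background}

For convex $\Omega$ the set $\cS$ is one point and $U$ is $C^2$, by Huisken \cite{hui}. For $n\ge2$, \v{S}e\v{s}um \cite{se} showed that $U$ need not be $C^3$, and Strehlke \cite{str} identified the possible leading terms. Huang and Zhu \cite{hz1,hz2} recently found the sharp thresholds. They are $C^{2,2/n}$ for $n\ge2$ and $C^{24,\alpha}$ in the plane, where an algebraic obstruction first appears at order $25$.

Without convexity, White \cite{w00,w03,w15} proved that each singularity is modeled on a cylinder $\Sp^{n-k}\times\RR^k$ with $0\le k\le n-1$, and that $\dim\cS\le n-1$. We write $\cS_k$ for the points of type $k$. Colding and Minicozzi proved that $U$ is twice differentiable \cite{cm16a} and that $\cS$ is rectifiable \cite{cm16b}. They also showed that $U$ is $C^2$ exactly when there is one singular time and $\cS$ is a closed connected $C^1$ submanifold of the dimension dictated by its type \cite{cm18}. Sun, Wang and Xue \cite{swx} proved that, after removing a set of dimension at most $k-1$, the stratum $\cS_k$ is locally \emph{contained} in a $k$-dimensional $C^{2,\alpha}$ submanifold. They ask whether it fills that submanifold, and they expect lower dimensional varieties to occur as well when $k\ge2$. For generic initial data $\cS$ is finite \cite{dhs}.

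These results allow $\cS_k$ to be a Cantor set of positive measure inside a submanifold. This does happen if the ambient metric may be perturbed: Tsiamis \cite{tsi} realizes every closed subset of $\RR^k$ as a first singular set, for smooth metrics close to the Euclidean one. This leaves two questions: \emph{which large sets can be critical sets of \eqref{eq:arrival}, and how regular is $U$ along them?}

\subsection{Main results}

Our first theorem describes the top dimensional part of the singular set completely.

\begin{theorem}\label{thm:top}
Let $n\ge2$. Then $\cS$ is the disjoint union of a closed embedded real analytic submanifold $\Gamma$ of dimension $n-1$, possibly empty, and a compact set $Z$ with $\dim_H Z\le n-2$. On each of the finitely many components of $\Gamma$, a whole connected component of the flow becomes extinct at a single time.
\end{theorem}

The boundary of $\Omega$ is not assumed to be analytic. Thin tubes around round spheres $\Sp^{n-1}$ and $\Sp^{n-2}$ show that $\Gamma$ can be nonempty and that the bound on $Z$ is optimal. In $\RR^4$, the singular set consists of finitely many closed analytic surfaces and a set of dimension at most one. In any dimension, if the flow survives its first singular time, then the singular set at that time has dimension at most $n-2$.

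Theorem \ref{thm:top} is the case $k=n-1$ of a statement about all strata. Call $p\in\cS_k$ \emph{collapsing} if, near $p$, the set $\cS$ is a $k$-dimensional real analytic submanifold contained in $\cS_k$, the function $U$ equals $U(p)$ on it, and $U<U(p)$ off it.

\begin{theorem}\label{thm:strata}
Let $1\le k\le n-1$. The collapsing points form an open and closed subset of $\cS_k$. The remaining points of $\cS_k$ form a set of Hausdorff dimension at most $k-1$.
\end{theorem}

We next turn to the regularity of $U$. Throughout the paper $m=n-k$.

\begin{theorem}\label{thm:reg}
Suppose that $U\in C^2(\Omega)$ and that $\cS$ is not a point. Then $\cS$ is a closed real analytic submanifold of some dimension $k\ge1$, and all its points are collapsing. Near any collapsing point of type $k$, whether or not $U$ is globally $C^2$,
\[
U\in C^{2,2/m}\ \text{ if } m\ge2,\qquad U\in C^{3,\alpha}\ \text{ for all }\alpha<1\ \text{ if } m=1 .
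\]
\end{theorem}

When $m=1$ the cross sections are convex plane curves. One might then expect the threshold $25$ of \cite{hz1}. The curvature of the singular set lowers it to $4$.

\begin{theorem}\label{thm:obstruction}
Let $p\in\cS_{n-1}$ be collapsing, and let $A$ be the second fundamental form of $\cS$ at $p$. If $U$ is $C^4$ near $p$, then $|\langle A,\nu\rangle|$ takes the same value for all unit normals $\nu$ at $p$. In particular, if $\Omega\subset\RR^3$ and $U\in C^4(\Omega)$, then $\cS$ is a single spherical singularity.
\end{theorem}

Thus Theorem \ref{thm:reg} is optimal for $m=1$. In $\RR^3$, \emph{every} $C^2$ arrival time with a cylindrical singularity, such as that of the marriage ring, is $C^{3,\alpha}$ and not $C^4$. For $m\ge2$ the exponent agrees with the sharp exponent for the cross section, but we do not construct examples with $k\geq1$ attaining it.

\begin{remark}
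Colding and Minicozzi \cite{cm16b} conjectured that $\cS$ has finitely many components; see \cite{zeng} for a conditional result. We do not prove this conjecture. Theorem \ref{thm:top} gives finiteness only for the part of dimension $n-1$. Our argument continues the flow holomorphically in all $k$ axial directions at once, and it does not give analyticity of the smaller sets left over in Theorem \ref{thm:strata}.
\end{remark}

\subsection{Strategy and new ingredients}

Near a point of $\cS_k$ the flow is a thin tube over a ball in $\RR^k$. Heuristically, each cross section has its own extinction time, and the singular points are the critical points of that function. If the function were analytic, Theorem \ref{thm:strata} would follow. But its domain shrinks as cross sections disappear, and it is only defined approximately. We address this in three steps.

\emph{(1) Complexification along the axis.}
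We describe the cross sections by their support functions. The resulting equation is rational, and a translation of the cross section enters only through its derivatives. We continue its solutions holomorphically in the axial variable, on complex domains that meet $\RR^k$ in the region where the flow is still a tube. This uses the parameter trick of Angenent \cite{ang}, and is done in Section \ref{sec:complex}.

\emph{(2) A holomorphic obstruction function.}
Stable manifold constructions are used at spherical singularities in \cite{str,hz1}. Here we carry one out at each complex axial point, treating the axial derivatives as a perturbation. This iteration loses derivatives, so we stop it after a large finite number of steps, as in Neishtadt's averaging method \cite{nei}. The distance from the flow to the resulting approximate stable manifold is a holomorphic function $\Phi_\tau$. It satisfies an almost linear recursion in the rescaled time $\tau$, with an additive error far smaller than any power of the scale. See Section \ref{sec:obstruction}.

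\emph{(3) Finite order or collapse.}
A bound on the vanishing order of $\Phi_\tau$ persists for all later times. If such a bound ever holds, the singular set is asymptotic to a proper analytic subset of $\RR^k$. If it never holds, then $\Phi_\tau$ is extremely small on almost all of its domain. The domain then shrinks by a summable amount, and the flow collapses over a ball of fixed size. See Section \ref{sec:dichotomy}.

Section \ref{sec:structure} deduces Theorems \ref{thm:top} and \ref{thm:strata} by a density argument. Similar uses of the vanishing order appear in the obstacle problem \cite{fz}. Section \ref{sec:regularity} proves Theorems \ref{thm:reg} and \ref{thm:obstruction}. It uses the operator $L_1$ and the resonance mechanism of \cite{hz1}.

\section{Preliminaries and setup}\label{sec:pre}

\subsection{Background on mean convex flow}

We identify a singular point of the flow with its position $q\in\Omega$; its time is $U(q)$. The rescaled flow at $q$ is $e^{\tau/2}(M_{U(q)-e^{-\tau}}-q)$. For $q\in\cS_k$ it converges to a unique cylinder $\Sp^m(\sqrt{2m})\times\RR^k$ of multiplicity one \cite{w03,w15,cm15}. For $R\ge R_0:=10\sqrt n$, let $E_q(R,\tau)$ be the $C^2$ norm of the function whose normal graph over this cylinder gives the rescaled flow in $B_R$. We set $E_q=\infty$ if there is no such function. We use the following facts.

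\begin{enumerate}
\item[(F1)] $U$ has bounded Hessian and is smooth off $\cS$ \cite{cm16a}. The set $\bigcup_{j\ge k}\cS_j$ is compact, by upper semicontinuity of the Gaussian density, and $\dim_H\bigcup_{j\le k}\cS_j\le k$ \cite{w97}.
\item[(F2)] Given $p\in\cS_k$ and a small $\eta>0$, there is $\tau_\eta$ such that $E_q(1/\eta,\tau)\le\eta$ for all $\tau\ge\tau_\eta$ and all $q\in\cS_k$ close enough to $p$ \cite{cm16b}.
\item[(F3)] Let $\cS_k^+$ be the set of points of $\cS_k$ at which the rescaled flow converges exponentially. It is relatively closed in $\cS_k$, and $\dim_H(\cS_k\setminus\cS_k^+)\le k-1$. At a point of $\cS_k^+$ the Gaussian $L^2$ norm of the graph function is $O(e^{-\tau/(2m)})$ \cite[Theorems 1.1 and 1.3]{swx}.
\item[(F4)] For each $\eta>0$ there is $\eta'>0$ with the following property. Let $\eps\le\eta'$, let $t$ be at least half the first singular time, and let $X$ lie on the axis of a cylinder $\Sp^m(\sqrt{2m\eps})\times\RR^k$. Suppose that $M_t$ contains a graph of $C^2$ norm at most $\eta'$ over this cylinder in $B(X,\sqrt\eps/\eta')$. Then in $B(X,\sqrt\eps/\eta)\times[t,t+(1-e^{-1})\eps]$ the flow is $\eta$-close in $C^{\lfloor1/\eta\rfloor}$ to the shrinking cylinder. Norms are taken at scale $\sqrt\eps$.
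\item[(F5)] If $U\in C^2(\Omega)$, then for some $k$ we have $\cS=\cS_k$, and this set is a closed connected $C^1$ submanifold of dimension $k$ \cite{cm18}.
\end{enumerate}
Fact (F4) follows from the convergence theorem of Haslhofer and Kleiner \cite{hk}. A sequence of counterexamples converges smoothly to a convex ancient flow with a round cylinder as a time slice, and such a flow is the shrinking cylinder.

\subsection{Uniform decay}

We need the decay in (F3) to be uniform in the point and valid on large balls. The next lemma is a supremum norm version of the non-concentration argument of \cite{swx}. Put $\mu=1/(4m)$.

\begin{lemma}\label{lem:decay}
Let $p\in\cS_k$. There are $c>0$ and $\tau_1$ such that, for all $q\in\cS_k^+$ near $p$,
\begin{equation}\label{eq:decay}
E_q(e^{c\tau},\tau)\le e^{-c\tau}\qquad(\tau\ge\tau_1).
\end{equation}
If $q,q'$ are two such points and $s=|q-q'|$, then $|U(q)-U(q')|\le Cs^{2+c}$. Moreover $q'$ lies within $Cs^{1+c}$ of the axis at $q$, and the two axes make an angle at most $Cs^c$.
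\end{lemma}

\begin{proof}
For $\delta$ small enough to apply (F4), and $N$ to be chosen, put
\[
d(\tau)=\sup_{R\ge R_0}R^{-N}\min\{\delta,E_q(R,\tau)\}.
\]
We claim that there are $N$ and $Y$ such that, whenever $d(\tau)$ is small,
\begin{equation}\label{eq:noncon}
d(\tau+1)\le\max\{e^{-1}d(\tau),\ E_q(Y,\tau+1)\}.
\end{equation}
Write $d=d(\tau)$ and $\varrho=(\delta/d)^{1/N}$. Use the length scale of time $\tau$, with axial variable $y$ and elapsed time $s$. By (F4), the flow remains a small smooth graph over the shrinking cylinder on $|y|\le\varrho-L$ until time $\tau+1$, for a fixed $L$. The graph function solves a linear parabolic equation with bounded coefficients. By the maximum principle it is bounded by
\[
e^{Cs}\Big(d\,\big(N+R_0+\sqrt{1+|y|^2}\,\big)^N+\exp\big(\sqrt{1+|y|^2}-\varrho+L\big)\Big),
\]
with $C$ independent of $N$. For $|y|\le0.9\varrho$ and $d$ small, the second term is at most $d$. Interior estimates now give
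\[
E_q(R,\tau+1)\le Cd\,(e^{-1/2}R+N+C)^N\qquad(R\le1.4\varrho).
\]
The right side is at most $Cd(R/1.4)^N$ when $R\ge Y=Y(N)$. For $R\ge1.4\varrho$ we have $\delta R^{-N}\le1.4^{-N}d$. Choosing $N$ with $C\cdot1.4^{-N}\le e^{-1}$ proves \eqref{eq:noncon}.

By (F3), interior estimates and \eqref{eq:noncon}, we have $d(\tau)=O(e^{-2\mu\tau})$ for each $q\in\cS_k^+$. Hence $e^{\mu j}d(\tau_0+j)$ attains its maximum over integers $j\ge0$. We claim that there are $\eta_0$ and $J$ such that it does so at some $j\le J$ whenever $d\le\eta_0$ on $[\tau_0,\infty)$.

Otherwise there is a sequence with $\eta_0\to0$ whose maximum points $j$ tend to infinity. Translate the maximum point to time $s=0$, and divide the graph function by the value of $d$ there. By the barrier above, a subsequence converges to a solution of
\[
v_s=\Delta v-\tfrac12y\cdot\nabla v+v,\qquad |v|\le Ce^{-\mu s}(1+|y|)^N\quad(s\in\RR),
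\]
on the cylinder. Since $d(-1)\le e^\mu d(0)$, inequality \eqref{eq:noncon} shows that $v\ne0$. But the eigenvalues of this operator lie in $\frac1{2m}\mathbb Z$, which does not contain $-\mu$. So each Gaussian Fourier coefficient of $v$ vanishes, a contradiction.

The claim and (F2) give $d(\tau)\le Ce^{-\mu\tau}$ uniformly for $q$ near $p$, which implies \eqref{eq:decay}. Finally, $|U(q)-U(q')|\le Cs^2$ by (F1). Apply \eqref{eq:decay} at both points at the time $U(q)-C's^2$, with $C'$ large. The two cylinders approximate the same hypersurface to relative accuracy $Cs^{c}$. Comparing their radii and axes gives the remaining assertions.
\end{proof}

\subsection{Notations}

From now on $B(z,R)$ denotes a ball in $\CC^k$. For a small $\lambda=\lambda(n)$, fixed in Lemma \ref{lem:step}, let
\[
W(b)=\bigcup_{y\in\RR^k,\ |y|<b}B\big(y,\lambda(b-|y|)\big).
\]
This is a convex domain with real points $\{|y|<b\}$. It satisfies $W(b-a)+B(0,\lambda a)\subset W(b)$.

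\begin{lemma}\label{lem:small}
There are $\omega,c,\gamma>0$, depending only on $n$, with the following property. Let $f$ be holomorphic on $W(b)$, with values in a Banach space, and let $\|f\|\le1$.
\begin{enumerate}
\item If $\|f\|\le\eta$ at the real points, then $\|f\|\le\eta^\omega$ on $W(0.9b)$.
\item If $\|f\|\le\eta$ on $B(0,\lambda b/8)$, then $\|f\|\le\eta^{cs^\gamma}$ on $W((1-s)b)$ for $0<s<1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (2), join $0$ to the given point by a chain of $O(\log(1/s))$ balls along the segment, with radii proportional to the distance from $\partial W(b)$. Apply Hadamard's three circles theorem in each ball. For (1), the two constants theorem in one variable at a time gives a bound on a polydisc of size comparable to $b$. Then use the same chain.
\end{proof}

\noindent\textbf{Convention.} Constants $C,c>0$ may change from line to line. They may depend on $\Omega$ and on the base point $p$, but not on $\tau$, on the axial position, or on a nearby singular point $q$. The rescaled time $\tau$ is always assumed to be large. We fix a H\"older exponent $\alpha_0\in(0,1)$.

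\section{Complexification of the flow}\label{sec:complex}

Fix $p\in\cS_k^+$. Choose coordinates $(x,z)\in\RR^{m+1}\times\RR^k$ in which $p=0$ and the axis at $p$ is $\{x=0\}$. Given a \emph{reference time} $T$, we write
\[
\eps=T-t,\qquad\tau=-\log\eps,\qquad r=\sqrt{2m\eps},\qquad\partial_i=\sqrt\eps\,\frac{\partial}{\partial z_i}.
\]

\subsection{The equation for the cross sections}

We say that the flow is a \emph{tube} over an open subset of $\RR^k$ if, over each $z$ in it, the slice of $K_t$ has a smooth strictly convex component that varies smoothly with $z$. Let $h(\theta,z,t)$, $\theta\in\Sp^m$, be the support function of this component. Derivatives on the unit sphere are denoted by $\nabla$. Put $\beta_i=h_{z_i}$ and $R=\nabla^2h+hg_{\Sp^m}$.

The hypersurface is parametrized by $(h\theta+\nabla h,z)$, and its normal is $(\theta,-\beta)/\sqrt{1+|\beta|^2}$. The tangent vectors $(\beta_i\theta,e_i)$ are orthogonal to the slice, and their Gram matrix is $\delta_{ij}+\beta_i\beta_j$. Up to the factor $(1+|\beta|^2)^{-1/2}$, the second fundamental form on these vectors is $-h_{z_iz_j}+R^{-1}(\nabla\beta_i,\nabla\beta_j)$, and its trace along the slice is $\tr R^{-1}$. Hence mean curvature flow becomes
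\begin{equation}\label{eq:support}
h_t=-\tr R^{-1}+g^{ij}\big(h_{z_iz_j}-R^{-1}(\nabla\beta_i,\nabla\beta_j)\big),\qquad g^{ij}=\delta_{ij}-\frac{\beta_i\beta_j}{1+\beta\cdot\beta}.
\end{equation}

Let $\Pi$ be the projection onto first spherical harmonics. Write
\[
h=\mathbf c(z,t)\cdot\theta+r(1+v),\qquad\Pi v=0,\qquad\xi_i=\mathbf c_{z_i}.
\]
Thus $\mathbf c$ is the center of the tube and $\xi$ is its slope. Equation \eqref{eq:support} reads
\begin{equation}\label{eq:F}
v_\tau+r^{-1}\mathbf c_\tau\cdot\theta=F[v,\xi],
\end{equation}
where, with $\cR=\nabla^2v+(1+v)g_{\Sp^m}$ and $\beta_i=\xi_i\cdot\theta+\sqrt{2m}\,\partial_iv$,
\[
F[v,\xi]=\frac{1+v}2-\frac{\tr\cR^{-1}}{2m}+g^{ij}\Big(\frac{\partial_i\xi_j\cdot\theta}{\sqrt{2m}}+\partial_i\partial_jv-\frac{\cR^{-1}(\nabla\beta_i,\nabla\beta_j)}{2m}\Big).
\]
This expression is rational, so it makes sense for small complex $v$ and $\xi$.

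A tilted shrinking cylinder has constant $\xi$ and
\[
v=\sigma(\xi):=\Big(1+\sum_i(\xi_i\cdot\theta)^2\Big)^{1/2}-1 .
\]
We therefore take as unknown
\[
u=(\hat v,\xi),\qquad\hat v=v-\sigma(\xi).
\]
It lies in the space $X$ of complex pairs with $\hat v\in C^{2,\alpha_0}(\Sp^m)$ and $\Pi\hat v=0$. From \eqref{eq:F} we get $v_\tau=(1-\Pi)F$ and $(\xi_i)_\tau\cdot\theta=\sqrt{2m}\,\partial_i\Pi F$. Hence
\begin{equation}\label{eq:system}
u_\tau=\cL u+G[u],\qquad\cL u=\Big(\frac{\Delta_{\Sp^m}\hat v}{2m}+\hat v,\ 0\Big),\qquad G[u]=G(u,\partial u,\partial^2u,\partial^3u).
\end{equation}

For a unit time interval $I$, let $X(I)$ and $Y(I)$ be the spaces of pairs of parabolic H\"older class $C^{2+\alpha_0,1+\alpha_0/2}$ and $C^{\alpha_0,\alpha_0/2}$ on $\Sp^m\times I$. The map $G$ is holomorphic near zero, from a product of copies of $X(I)$ to $Y(I)$. Since tilted cylinders are solutions,
\begin{equation}\label{eq:Gzero}
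G\big((0,\xi),0,0,0\big)=0,\qquad D_uG(0,0,0,0)=0 .
\end{equation}

\subsection{Holomorphic continuation}

\begin{lemma}\label{lem:step}
There is $\lambda>0$ such that for each small $\delta_1>0$ there are $\delta_0,L>0$ with the following property. Suppose that at time $\tau$ the flow is a tube over $\{|z|<b\}$, and that $u(\cdot,\tau)$ extends holomorphically to $W(b)$ with $\|u\|_X\le\delta_0$. Then the flow remains a tube over $\{|z|<b-L\sqrt\eps\}$ on $I=[\tau,\tau+1]$. Moreover $u$ extends holomorphically to $W(b-L\sqrt\eps)$, with $\|u\|_{X(I)}\le\delta_1$.
\end{lemma}

\begin{proof}
Scale so that $\eps=1$ at time $\tau$. Freeze the center by writing $h=\mathbf c^0\cdot\theta+r(1+w)$, where $\mathbf c^0=\mathbf c(\cdot,\tau)$, and let $\xi^0$ be the slope of $\mathbf c^0$. Then $w_\tau=F[w,\xi^0]$. The linearization of this equation in $w$ at zero is $\frac1{2m}\Delta_{\Sp^m}+\eps\Delta_z+1$.

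By Cauchy's estimates and (F4), the real tube persists over $\{|z|<b-L/8\}$. There $w$ and $\xi^0$ are as small as we like in $C^4$, once $L$ is large and $\delta_0$ is small. Multiply $w$ and $\xi^0$ by a cutoff in $z$ that equals $1$ for $|z|\le b-L/4$. The cut off function solves the same equation on $\Sp^m\times\RR^k$, up to a small source term supported in $|z|\ge b-L/4$.

Choose a smooth function $\chi\ge0$ on $\RR^k$ with
\[
b-L/2-|y|\le\chi(y)\le(b-L/3-|y|)_+
\]
whose derivatives of orders $1$ to $4$ are bounded by $C(n)$. For $\zeta\in\RR^k$ with $|\zeta|<\lambda$, substitute $z=y+\zeta\chi(y)$. The source term is unchanged. The new equation has coefficients that are rational in $\zeta$, and it involves $\xi^0(y+\zeta\chi(y))$. Both the equation and its initial data extend holomorphically to $\zeta\in B(0,\lambda)$, by the hypothesis on $W(b)$.

If $\lambda$ is small, the new linear part is a small perturbation of the old one in H\"older norms. Schauder's estimate and the contraction mapping theorem then give a unique small solution $w^\zeta$ on $\Sp^m\times\RR^k\times I$, which is holomorphic in $\zeta$. For real $\zeta$, uniqueness gives $w^\zeta(y)=w(y+\zeta\chi(y))$.

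Hence $\zeta\mapsto w^\zeta(y)$ continues $w$ to $B(y,\lambda\chi(y))$. Two such balls that meet have an open set of real points in common, so these continuations agree. They cover $W(b-L/2)$. Finally, $v=(1-\Pi)w$ and $\xi_i\cdot\theta=\xi_i^0\cdot\theta+\sqrt{2m}\,\partial_i\Pi w$. Cauchy's estimates bound these on $W(b-L)$.
\end{proof}

The constant $\delta_1$ will be fixed in Section \ref{sec:obstruction}, and this fixes $\delta_0$ and $L$. For $q=(x_q,z_q)\in\cS_k^+$ near $p$, let $\xi_q$ be the slope of the axis at $q$. By Lemma \ref{lem:decay}, $\xi_q\to0$ as $q\to p$.

\begin{proposition}\label{prop:near}
Let $q\in\cS_k^+$ be near $p$, and take $T=U(q)$. For all large $\tau$, uniformly in $q$, the function $u(\cdot,\tau)$ extends holomorphically to $z_q+W(e^{c\tau}\sqrt\eps)$, and
\[
\|u-(0,\xi_q)\|_X\le e^{-c\tau}\quad\text{there}.
\]
\end{proposition}

\begin{proof}
Translate $z_q$ to $0$. By \eqref{eq:decay}, (F4) and interpolation, the estimate holds at real points, say with exponent $c_1$.

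We first obtain a continuation to $W(R_1\sqrt\eps)$, with $R_1=100L$, at any sufficiently large time $\tau_0$. Repeat the proof of Lemma \ref{lem:step} on $[\tau_0-1,\tau_0]$, using the axis at $q$ as the frozen center and the substitution $z=y+(\tau-\tau_0+1)\zeta\chi(y)$. This substitution is the identity initially, so no complex initial data are needed. It adds a first order term with coefficients bounded in terms of $R_1$, which only changes the Schauder constant. The real solution is as small as we like when $\tau_0$ is large and $q$ is near $p$. We conclude that $\|u\|_X\le\delta_0$ on $W(R_1\sqrt\eps)$.

Now let $c_2=\min\{c_1,1/20\}$. Suppose that $\|u\|_X\le\delta_0$ on $W(R\sqrt\eps)$ at time $\tau$, where $R_1\le R\le e^{c_1\tau}$. Lemma \ref{lem:step} bounds $u(\cdot,\tau+1)$ on $W((R-L)\sqrt\eps)$. The real estimate and Lemma \ref{lem:small}(1) then give $\|u-(0,\xi_q)\|_X\le e^{-c\tau}$ on $W(0.9(R-L)\sqrt\eps)$. This domain contains $W(e^{c_2}R\sqrt{\eps/e})$. So the hypothesis holds at time $\tau+1$ with $e^{c_2}R$ in place of $R$. Induction, starting from every $\tau_0$ in a fixed unit interval, proves the proposition.
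\end{proof}

\section{The obstruction function}\label{sec:obstruction}

With $\gamma$ from Lemma \ref{lem:small}, put
\[
\kappa=\kappa(\tau)=\lceil\tau^{4\gamma+4}\rceil,\qquad\ell=\ell(\tau)=\kappa^3\sqrt\eps .
\]
Each iteration below costs $O(\kappa^2\sqrt\eps)$ in the radius of a complex ball, which is negligible compared with $\ell$.

\subsection{An approximate stable manifold}

The operator $\cL$ has the simple eigenvalue $1$, with eigenvector $\one=(1,0)$. The corresponding coordinate $\pi u$ is the mean of $\hat v$. The kernel of $\cL$ consists of the pairs $(0,\xi)$, and the rest of the spectrum lies in $(-\infty,-1/m]$. We write $u^s=u-(\pi u)\one$. For $V=(\hat v,\xi)$ and $g$ defined on $[\tau,\infty)$, put $I_i=[\tau+i,\tau+i+1]$ and
\[
\|V\|_\tau=\sup_{i\ge0}\big(e^{\mu i}\|\hat v\|_{X(I_i)}+\|\xi\|_{X(I_i)}\big),\qquad|g|_\tau=\sup_{i\ge0}e^{\mu i}\|g\|_{Y(I_i)} .
\]
Given $a\in X$ with $\pi a=0$, there is a unique solution $V=\mathcal T(a,g)$ of $V_\tau=\cL V+g$ with finite norm and $V^s(\tau)=a$. It is obtained by integrating $\pi V$ backward from infinity and the other components forward. Since $0<\mu<1/m$, Schauder's estimate gives
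\begin{equation}\label{eq:linear}
\|\mathcal T(a,g)\|_\tau\le C(\|a\|_X+|g|_\tau).
\end{equation}
On the single interval $I_0$, the same estimate holds for the initial value problem with full initial data.

\begin{lemma}\label{lem:lip}
Let $V,V'$ be holomorphic on $B=B(z,\kappa\sqrt\eps)$, with norms at most a small $\delta$ there. Then
\[
\big|G[V]-G[V']\big|_\tau(z)\le C(\delta+\kappa^{-1})\sup_B\|V-V'\|_\tau .
\]
The same holds with all norms taken on $I_0$.
\end{lemma}

\begin{proof}
By Cauchy's estimates, the arguments $\partial V,\partial^2V,\partial^3V$ of $G$ are bounded on $I_i$ by $C\kappa^{-1}e^{-i/2}\sup_B\|V\|_\tau$. The same applies to $V'$ and to $V-V'$. By \eqref{eq:Gzero}, the derivative of $G$ in $\hat v$ is $O(\delta)$. Its derivative in $\xi$ is bounded by $C$ times the size of $\hat v$ and of the differentiated arguments, and so by $C\delta e^{-\mu i}$. The lemma follows since $\mu<1/2$.
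\end{proof}

Fix $\delta_1$ so small that, for $\delta\le\delta_1$ and $\tau$ large, the constant in Lemma \ref{lem:lip} and its product with the constant in \eqref{eq:linear} are at most $e^{-3}$. We may take $\delta_0$ much smaller than $\delta_1$.

\begin{lemma}\label{lem:compare}
Let $V,V'$ be holomorphic on $B=B(z,\kappa^2\sqrt\eps)$, with norms at most $\delta_1$. Suppose that they solve \eqref{eq:system} up to source terms $g,g'$. Then
\[
\|V-V'\|_\tau(z)\le C\sup_B\big(\|(V-V')^s(\tau)\|_X+|g|_\tau+|g'|_\tau\big)+e^{-3\kappa}.
\]
The same holds on $I_0$, with $(V-V')(\tau)$ in place of $(V-V')^s(\tau)$.
\end{lemma}

\begin{proof}
By \eqref{eq:linear} and Lemma \ref{lem:lip}, the norm of $V-V'$ at a point is at most the data and source terms there, times $C$, plus $e^{-3}$ times its supremum within distance $\kappa\sqrt\eps$. Iterate this $\kappa$ times.
\end{proof}

\begin{definition}\label{def:Phi}
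Given $u(\cdot,\tau)$, put $V_0=0$ and $V_{i+1}=\mathcal T(u^s(\tau),G[V_i])$. Set $V^\tau=V_{\kappa+1}$. The \emph{obstruction function} at time $\tau$ is
\[
\Phi_\tau(z)=\pi\big(u(z,\tau)-V^\tau(z,\tau)\big).
\]
\end{definition}

Thus $u(\tau)=V^\tau(\tau)+\Phi_\tau\one$. Suppose that $u(\cdot,\tau)$ is holomorphic on $B(z,3\kappa^2\sqrt\eps)$, with norm at most $\delta\ll\delta_1$. By Lemma \ref{lem:lip}, the iterates have norm at most $C\delta$, and their differences contract by $e^{-3}$, on balls that shrink by $\kappa\sqrt\eps$ at each step. So $V^\tau$ and $\Phi_\tau$ are holomorphic near $z$, and
\begin{equation}\label{eq:V}\|V^\tau\|_\tau+|\Phi_\tau|\le C\delta,\qquad V^\tau\text{ solves \eqref{eq:system} up to a source with }|g|_\tau\le e^{-3\kappa}.
\end{equation}
Since $G$ is a differential operator in $z$, the value $\Phi_\tau(z)$ depends only on the germ of $u(\cdot,\tau)$ at $z$. In particular it does not depend on the domain to which $u$ has been continued.

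\subsection{Evolution of the obstruction}

\begin{proposition}\label{prop:evolve}
Suppose that $u(\cdot,\tau)$ is holomorphic on $B(z,2\ell)$ with norm at most $\delta\le\delta_0$. Suppose that $u$ is holomorphic there with $\|u\|_{X(I_0)}\le\delta_1$. Put $\Theta=\sup_{B(z,\ell)}|\Phi_\tau|$. Then, at $z$,
\begin{align}
|\Phi_{\tau+1}-e\,\Phi_\tau|&\le C(\delta+\kappa^{-1})\Theta+e^{-\kappa},\label{eq:rec}\\
\|u-V^\tau\|_{X(I_0)}+\|V^{\tau+1}-V^\tau\|_{\tau+1}&\le C\Theta+e^{-\kappa}.\label{eq:drift}
\end{align}
\end{proposition}

\begin{proof}
Let $w=u-V^\tau$ on $I_0$, so that $w(\tau)=\Phi_\tau\one$. Lemma \ref{lem:compare} gives $\|w\|_{X(I_0)}\le C\Theta+Ce^{-3\kappa}$ on $B(z,\ell/2)$. In particular $u$ has norm at most $C\delta+Ce^{-3\kappa}$ there. Duhamel's formula and Lemma \ref{lem:lip} then give, on $B(z,\ell/3)$,
\[
\|w(\tau+1)-e\,\Phi_\tau\one\|_X\le\eta:=C(\delta+\kappa^{-1})\Theta+Ce^{-3\kappa}.
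\]
We have $(V^{\tau+1}-V^\tau)^s(\tau+1)=w^s(\tau+1)$, which has norm at most $C\eta$. Restricting to a later half line does not increase our norms. So Lemma \ref{lem:compare} at time $\tau+1$ gives $\|V^{\tau+1}-V^\tau\|_{\tau+1}(z)\le C\eta$. Both estimates follow, since
\[
\Phi_{\tau+1}=\pi w(\tau+1)-\pi(V^{\tau+1}-V^\tau)(\tau+1).\qedhere
\]
\end{proof}

We also need to compare two reference times $T$ and $T'$ at the same time $t$. Primes denote the objects defined using $T'$.

\begin{proposition}\label{prop:shift}
Suppose that $u(\cdot,\tau)$ is holomorphic on $B(z,\ell)$ with norm at most $\delta\le\delta_0$. Suppose that $a=(\eps/\eps')^{1/2}-1$ satisfies $|a|\le\delta$. Then
\[
|\Phi'_{\tau'}(z)-\Phi_\tau(z)-a|\le C(\delta+\kappa^{-1})|a|+e^{-\kappa}.
\]
\end{proposition}

\begin{proof}
We have $\xi'=\xi$ and $1+v'=(1+a)(1+v)$. Hence $u'(\tau')=u(\tau)+a\one+O(\delta|a|)$. Shift $V'^{\tau'}$ in time so that it starts at $\tau$. It solves \eqref{eq:system} with $\partial$ replaced by $(1+a)^{-1}\partial$, up to a source of size $e^{-2\kappa}$. By Cauchy's estimates, this replacement is a further source of size $C\delta|a|$. Lemma \ref{lem:compare} now bounds $V'^{\tau'}-V^\tau$ by $C\delta|a|+Ce^{-2\kappa}$, and the claim follows from Definition \ref{def:Phi}.
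\end{proof}

\section{Finite order or collapse}\label{sec:dichotomy}

\subsection{Persistence of the order}

For $f$ holomorphic near $0\in\CC^k$, let $\|f\|_\rho$ be its $L^2$ mean over the sphere $\{|z|=\rho\}\subset\CC^k$. Let $f^{\le N}$ be its Taylor polynomial of degree $N$, and put $f^{>N}=f-f^{\le N}$. Homogeneous polynomials of different degrees are orthogonal on the sphere. So for $\rho'\le\rho$,
\begin{equation}\label{eq:hardy}
\|f^{\le N}\|_{\rho'}\ge(\rho'/\rho)^N\|f^{\le N}\|_\rho,\qquad\|f^{>N}\|_{\rho'}\le(\rho'/\rho)^{N+1}\|f^{>N}\|_\rho .
\end{equation}

Let $q\in\cS_k^+$ be near $p$, take $T=U(q)$, and expand around $z_q$. Let $\rho(\tau)$ be one of the two radii $\kappa^4\sqrt\eps$ and $\kappa^5\sqrt\eps$. By Proposition \ref{prop:near} and Lemma \ref{lem:step}, Proposition \ref{prop:evolve} applies on $B(z_q,2\rho)$, with $\delta$ as small as we like.

\begin{definition}
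We say that $\Phi_\tau$ has \emph{order at most $N$} at radius $\rho$ if
\[
\|\Phi_\tau^{\le N}\|_\rho\ge\max\big\{\|\Phi_\tau^{>N}\|_\rho,\ e^{-\kappa/2}\big\}.
\]
\end{definition}

\begin{lemma}\label{lem:order}
Let $\tau$ be large and $N\le\sqrt\kappa$. If $\Phi_\tau$ has order at most $N$ at radius $\rho(\tau)$, then $\Phi_{\tau+1}$ has order at most $N$ at radius $\rho(\tau+1)$, and
\begin{equation}\label{eq:growth}
\|\Phi_{\tau+1}^{\le N}\|_{\rho(\tau+1)}\ge e^{3/4-N/2}\,\|\Phi_\tau^{\le N}\|_{\rho(\tau)} .
\end{equation}
In particular, $\Phi_\tau$ never has order at most $1$.
\end{lemma}

\begin{proof}
Write $\rho=\rho(\tau)$ and $\rho'=\rho(\tau+1)$, so that $e^{-1/2}\le\rho'/\rho\le e^{-1/4}$. By the mean value inequality, the $L^2$ mean of $\sup_{B(z,\ell)}|\Phi_\tau|$ over the sphere of radius $\rho'$ is at most $C\|\Phi_\tau\|_{\rho'+2\ell}$. Since $\rho'+2\ell\le\rho$ and $N\ell/\rho'\to0$, the hypothesis and \eqref{eq:hardy} give
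\[
\|\Phi_\tau\|_{\rho'+2\ell}\le\sqrt2\,\|\Phi_\tau^{\le N}\|_{\rho'+2\ell}\le2\|\Phi_\tau^{\le N}\|_{\rho'} .
\]
Also $\|\Phi_\tau^{\le N}\|_{\rho'}\ge e^{-N/2-\kappa/2}$, which is much larger than $e^{-\kappa}$. Thus \eqref{eq:rec} gives
\[
\|\Phi_{\tau+1}-e\,\Phi_\tau\|_{\rho'}\le\tfrac1{100}\|\Phi_\tau^{\le N}\|_{\rho'} .
\]
By \eqref{eq:hardy} we have $\|\Phi_\tau^{>N}\|_{\rho'}\le e^{-1/4}\|\Phi_\tau^{\le N}\|_{\rho'}$. The last two inequalities show that the low part of $\Phi_{\tau+1}$ dominates its high part, and they give \eqref{eq:growth}. The lower bound by $e^{-\kappa(\tau+1)/2}$ follows because $\kappa(\tau+1)-\kappa(\tau)\ge\sqrt\kappa\ge N$.

If $N=1$, then \eqref{eq:growth} makes $\Phi_\tau$ grow exponentially. This contradicts \eqref{eq:V} and Proposition \ref{prop:near}.
\end{proof}

Now take $q=p$ and $\rho=\kappa^5\sqrt\eps$. Fix a large $\tau_*$ and consider only $\tau\in\tau_*+\mathbb N$. We say that $p$ has \emph{finite order} if, for some such $\tau$ and some $N\le\sqrt\kappa$, the function $\Phi_\tau$ has order at most $N$ at radius $\rho$.

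\subsection{Points of finite order}

A \emph{blow-up} of $\cS_k^+$ at $p$ is a Hausdorff limit of the closures of $s_i^{-1}(\cS_k^+-p)\cap\overline{B}_1$, where $s_i\to0$. By Lemma \ref{lem:decay} it lies in the axis $\{0\}\times\RR^k$.

\begin{proposition}\label{prop:finite}
If $p$ has finite order, then each blow-up of $\cS_k^+$ at $p$ lies in the zero set of a nonzero real analytic map on a ball in $\RR^k$. In particular, it has Hausdorff dimension at most $k-1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:order}, there is a fixed $N$ such that $\Phi_\tau$ has order at most $N$ for all large $\tau\in\tau_*+\mathbb N$, and $\|\Phi_\tau\|_\rho\ge e^{-C\tau}$. Choose such times $\tau_i$ with $1/10\le s_i/\rho_i\le1/2$, where $\rho_i=\rho(\tau_i)$. Put $M_i=\|\Phi_{\tau_i}\|_{\rho_i}$. Along a subsequence, $s_i/\rho_i$ converges, and
\[
\Phi_{\tau_i}(\rho_i\zeta)/M_i\longrightarrow f(\zeta)
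\]
locally uniformly in the unit ball of $\CC^k$. We have $\|f^{\le N}\|_1\ge1/\sqrt2$, so $f\ne0$.

Let $q_i\in\cS_k^+$ satisfy $|q_i|\le s_i$ and $z_{q_i}/\rho_i\to\zeta_0$. Use the reference time $T'=U(q_i)$ at the time $t$ corresponding to $\tau_i$. By Lemma \ref{lem:decay}, $|T'-T|\le C\rho_i^{2+c}$. So the number $a_i$ of Proposition \ref{prop:shift} is $O(e^{-c\tau_i})$. That proposition and Proposition \ref{prop:near} give
\[
\Phi'_{\tau_i'}=\Phi_{\tau_i}+a_i+o(|a_i|+M_i)\quad\text{on }B(0,\rho_i).
\]
After passing to a further subsequence,
\[
\Phi'_{\tau_i'}(\rho_i\zeta)/(M_i+|a_i|)\longrightarrow\alpha f(\zeta)+\beta,\qquad|\alpha|+|\beta|=1 .
\]

Suppose that this limit has nonzero value or nonzero gradient at $\zeta_0$. Expand $\Phi'_{\tau_i'}$ around $z_{q_i}$, and use the smaller radius $\rho_i'=\kappa(\tau_i')^4\sqrt{\eps'}$. The ratio $\rho_i'/\rho_i$ is comparable to $1/\kappa$. At radius $\rho'_i$, the part of degree at most one has norm at least $c\kappa^{-1}(M_i+|a_i|)$, which exceeds $e^{-\kappa(\tau_i')/2}$. The remainder has norm at most $C\kappa^{-2}(M_i+|a_i|)$. So $\Phi'_{\tau_i'}$ has order at most $1$ at $q_i$, contradicting Lemma \ref{lem:order}.

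Hence $\alpha f(\zeta_0)+\beta=0$ and $\alpha Df(\zeta_0)=0$. It follows that $\alpha\ne0$, and so $Df(\zeta_0)=0$. Taking $q_i=p$, for which $\beta=0$, gives $f(0)=0$. Therefore $f$ is not constant, and $Df$ does not vanish identically on the real points of the ball. A dilate of the blow-up lies in its zero set.
\end{proof}

\subsection{Points of infinite order}

\begin{proposition}\label{prop:collapse}
If $p$ does not have finite order, then there is $b>0$ such that, for all large $\tau$, the flow is a tube over $\{|z|<b\}$ and $u$ is holomorphic on $W(b)$ with
\begin{equation}\label{eq:collapse}
\|u\|_X\le\delta_0,\qquad\|\hat v\|_{C^{2,\alpha_0}}\le Ce^{-\mu\tau}.
\end{equation}
The point $p$ is collapsing, and the nearby singular points belong to $\cS_k^+$.
\end{proposition}

\begin{proof}
Let $\tau_0\in\tau_*+\mathbb N$ be large and put $\tau_j=\tau_0+j$. Define
\[
b_0=\kappa(\tau_0)^6e^{-\tau_0/2},\qquad b_{j+1}=(1-\tau_j^{-2})b_j-3\ell(\tau_j)/\lambda .
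\]
We have $\sum_j\tau_j^{-2}\le C/\tau_0$ and $\sum_j\ell(\tau_j)\le Cb_0/\kappa(\tau_0)^3$. Hence $b_j\ge b_0/2$ for all $j$.

We prove by induction that the flow at time $\tau_j$ is a tube over $\{|z|<b_j\}$, that $u(\cdot,\tau_j)$ and $V^{\tau_j}$ are holomorphic on $W(b_j)$, and that $\|u\|_X\le\delta_0$ there. Let $m_j$ and $n_j$ be the suprema over $W(b_j)$ of the $\hat v$ part and the $\xi$ part of $\|V^{\tau_j}\|_{\tau_j}$. We prove at the same time that
\begin{equation}\label{eq:track}
m_{j+1}\le e^{-\mu}m_j+Ce^{-\tau_j},\qquad n_{j+1}\le n_j+Ce^{-\tau_j}.
\end{equation}
By Proposition \ref{prop:near} and \eqref{eq:V}, the case $j=0$ holds, with $m_0+n_0\le Ce^{-c\tau_0}$.

Assume the statement up to $j$, and write $\tau=\tau_j$. Then $|\Phi_\tau|\le1$ on $W(b_j)$. Let $N=\lfloor\sqrt\kappa\rfloor$ and $R=\lambda b_j/4\ge\rho$. Since $B(0,4R)\subset W(b_j)$, we have $\|\Phi_\tau^{>N}\|_R\le2^{-N}$ by \eqref{eq:hardy}. The function $\Phi_\tau$ does not have order at most $N$ at radius $\rho$. Hence \eqref{eq:hardy} also gives
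\[
\|\Phi_\tau^{\le N}\|_R\le\max\big\{\|\Phi_\tau^{>N}\|_R,\ (R/\rho)^Ne^{-\kappa/2}\big\}\le2^{-N}.
\]
Here we used $R/\rho\le e^\tau$ and $N\tau\ll\kappa$. So $|\Phi_\tau|\le C2^{-N}$ on $B(0,R/2)$. Apply Lemma \ref{lem:small}(2) with $s=\tau^{-2}$. Since $Ns^\gamma\ge\tau^2/2$, we obtain
\begin{equation}\label{eq:tiny}
|\Phi_\tau|\le e^{-c\tau^2}\le e^{-\tau}\quad\text{on }W\big((1-\tau^{-2})b_j\big).
\end{equation}

By Lemma \ref{lem:step}, the tube persists until $\tau_{j+1}$, and Proposition \ref{prop:evolve} applies at each point of $W(b_{j+1})$ with $\Theta\le e^{-\tau}$. Estimate \eqref{eq:drift} gives \eqref{eq:track}. It also gives
\[
\|u\|_{X([\tau_j,\tau_{j+1}])}\le m_j+n_j+Ce^{-\tau_j}\le Ce^{-c\tau_0}\le\delta_0
\]
on $W(b_{j+1})$. This completes the induction. Since $m_j\le Ce^{-\mu j}$, estimate \eqref{eq:collapse} follows with $b=b_0/2$.

Decrease $b$. By Cauchy's estimates the axial derivatives $\partial^ju$ are $O(\sqrt\eps)$ for $j\ge1$. Since $F$ vanishes on tilted cylinders, $F=O(\eps^\mu)$. The center $\mathbf c$ extends holomorphically to $W(b)$ because its gradient $\xi$ does, and $\mathbf c_\tau\cdot\theta=r\,\Pi F$. Therefore $\mathbf c$ converges to a holomorphic map $\mathbf c^\infty$. On a smaller domain, with $\xi^\infty$ the slope of $\mathbf c^\infty$,
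\begin{equation}\label{eq:limit}
\eps^{-1/2}|\mathbf c-\mathbf c^\infty|+|\xi-\xi^\infty|+\|\hat v\|_{C^{2,\alpha_0}}\le C\eps^\mu .
\end{equation}
The nested tubes shrink to the analytic graph $\{(\mathbf c^\infty(z),z)\}$ at time $T$. Every other point near $p$ lies on a smooth part of $M_t$ for some $t<T$. By \eqref{eq:limit}, the rescaled flow at each point of the graph converges exponentially to the cylinder around its tangent plane. Hence $p$ is collapsing.
\end{proof}

At a collapsing point of $\cS_k^+$ the blow-up has dimension $k$. So the two propositions show that \emph{a point of $\cS_k^+$ is collapsing if and only if it does not have finite order}. A collapsing point of $\cS_k$ always lies in $\cS_k^+$. Indeed, by (F3) it is a limit of points of $\cS_k^+$, and this set is relatively closed.

\section{Structure of the singular set}\label{sec:structure}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
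Let $Z_k$ be the set of non-collapsing points of $\cS_k^+$. Suppose that $\mathcal H^s(Z_k)>0$ for some $s>k-1$. By the density theorem \cite[2.10.19]{fed}, there are $p\in Z_k$ and $s_i\to0$ with
\[
\mathcal H^s_\infty\big(Z_k\cap B_{s_i}(p)\big)\ge c\,s_i^s .
\]
Hausdorff content is upper semicontinuous under Hausdorff convergence of compact sets. So some blow-up of $\cS_k^+$ at $p$ has positive $\mathcal H^s$ measure. But $p$ has finite order, which contradicts Proposition \ref{prop:finite}. Together with (F3), this proves the dimension bound.

The collapsing points are open in $\cS_k$ by definition. Suppose that $p\in\cS_k$ is a limit of collapsing points and is not collapsing. Then $p\in\cS_k^+$. By (F1) and (F3), the set $\cS_k^+$ is closed in a neighborhood of $p$. By Lemma \ref{lem:decay}, it is there a Lipschitz graph over a subset of the axis at $p$. The collapsing points project to an open set $G\subset\RR^k$, with $0\in\overline G\setminus G$.

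Take a point of $G$ close to $0$, and the largest open ball around it that is contained in $G$. Its boundary contains the projection of a non-collapsing point $p'\in\cS_k^+$. Any blow-up of $\cS_k^+$ at $p'$ projects onto a set containing a $k$-dimensional half ball. This contradicts Proposition \ref{prop:finite} at $p'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Let $\Gamma$ be the set of collapsing points of $\cS_{n-1}$. By (F1) and Theorem \ref{thm:strata} it is compact. So it is a closed analytic submanifold with finitely many components. It is open in $\cS$, and hence $Z=\cS\setminus\Gamma$ is compact. The bound on $\dim_HZ$ follows from (F1) and Theorem \ref{thm:strata}.

On a component $\Gamma_0$ of $\Gamma$, the function $U$ has a constant value $T$, and $U<T$ at all other points near $\Gamma_0$. So for $t<T$ close to $T$, the component of $K_t$ containing $\Gamma_0$ lies in a small neighborhood of $\Gamma_0$. It becomes extinct on $\Gamma_0$ at time $T$.
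\end{proof}

\section{Optimal regularity and the obstruction at order four}\label{sec:regularity}

Let $p\in\cS_k$ be collapsing, let $\Gamma$ be the singular set near $p$, and put $f=U(p)-U$. In this section $(y,x)$ are Fermi coordinates, with $y\in\Gamma$ and $x$ normal to $\Gamma$ at $y$. We write $\theta=x/|x|$. Let $A$ be the second fundamental form of $\Gamma$ and let $H=\tr A$. Define a symmetric endomorphism $S$ of the normal bundle by
\[
\langle Sx,x\rangle=|\langle A,x\rangle|^2 .
\]
We write $\cO(|x|^\beta)$ for a function that is $O(|x|^\beta)$ together with all its derivatives with respect to $y$, $\theta$ and $\log|x|$.

\subsection{The equation in Fermi coordinates}

\begin{lemma}\label{lem:fermi}
For some $\beta\in(0,1]$ we have $f=|x|^2/(2m)+\cO(|x|^{2+\beta})$, and
\begin{equation}\label{eq:fermi}
\Delta_xf-\frac{D_x^2f(D_xf,D_xf)}{|D_xf|^2}-\langle H+Sx,D_xf\rangle=1+\cO(|x|^{2+\beta}).
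\end{equation}
\end{lemma}

\begin{proof}
By Cauchy's estimates, \eqref{eq:limit} holds for derivatives of all orders in $z$. Derivatives of all orders in $\theta$ are bounded, by (F4). By interpolation and the equation, all mixed derivatives in $(\theta,z,\tau)$ of the three quantities in \eqref{eq:limit} decay like a fixed positive power of $\eps$.

The change from the coordinates $(z,x-\mathbf c^\infty(z))$ of Section \ref{sec:complex} to Fermi coordinates is smooth and preserves $\Gamma$. After dividing the normal variables by $\sqrt\eps$, it depends smoothly on $\sqrt\eps$ up to $\eps=0$. At $\eps=0$ it takes the cross sections of tilted cylinders to round spheres. So $M_t$ is a radial graph $|x|=\sqrt{2m\eps}\,(1+w)$, where $w$ and all its derivatives in $(y,\theta,\tau)$ are $O(\eps^{\beta/2})$ for some $\beta\in(0,1]$. Solving for $\eps=f$ gives the first claim.

By \eqref{eq:arrival}, $\Delta f-D^2f(Df,Df)/|Df|^2=1$. The function $|x|^2$ is constant along directions that are horizontal for the normal connection. So all horizontal derivatives of $f$ are $\cO(|x|^{2+\beta})$, and they contribute only to the error in \eqref{eq:fermi}. The volume density is $J=\det(I-\langle A,x\rangle)$, and $D_x\log J=-H-Sx+\cO(|x|^2)$. This gives the first order term in \eqref{eq:fermi}.
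\end{proof}

The linearization of the first two terms of \eqref{eq:fermi} at $|x|^2/(2m)$ is $|x|^{-2}L_1$, where
\[
L_1P=|x|^2\Delta_xP-D_x^2P(x,x)
\]
is the operator of \cite{hz1}. If $Y_l$ is a spherical harmonic of degree $l$ on $\Sp^m$, then
\begin{equation}\label{eq:L1}
L_1\big(|x|^dY_l\big)=\big(md-l(l+m-1)\big)|x|^dY_l .
\end{equation}

\subsection{Regularity}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Suppose that $U\in C^2(\Omega)$ and that $\cS$ is not a point. By (F5), $\cS=\cS_k$ is a connected $C^1$ manifold of dimension $k\ge1$. By Theorem \ref{thm:strata}, its collapsing points form a nonempty open and closed subset. So all its points are collapsing, and $\cS$ is analytic.

Now work near a collapsing point. Put $P_3=|x|^2\langle H,x\rangle/(2m^2)$. By \eqref{eq:L1}, $|x|^{-2}L_1P_3=\langle H,x\rangle/m$. Write
\[
f=\frac{|x|^2}{2m}+P_3+|x|^2g,\qquad s=-\log|x| .
\]
Suppose that $g=\cO(|x|^\beta)$ with $0<\beta\le1$. This holds for some $\beta$ by Lemma \ref{lem:fermi}. Expanding \eqref{eq:fermi} to first order, and using the choice of $P_3$, gives
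\[
g_s=\frac1m\Delta_{\Sp^m}g+2g+\cO(e^{-2\beta s}).
\]
The operator on the right has eigenvalues $2$ and $1$, followed by eigenvalues at most $-2/m$. Since $g\to0$, we integrate the first two modes backward from $s=\infty$ and the others forward. This can be done in every Sobolev norm on $\Sp^m$ and for every derivative in $y$; derivatives in $s$ are then read from the equation. We find that
\[
g=\cO\big(|x|^{\min\{2\beta,2/m\}}\big)\quad\text{if }\beta\ne1/m .
\]
If $\beta=1/m$, the same bound holds for $g$ and its derivatives with an extra factor $|\log|x||$.

Let $m\ge2$. Iterating, and avoiding the value $\beta=1/m$, we obtain
\[
f=|x|^2/(2m)+\cO(|x|^{2+2/m}).
\]
The remainder has second derivatives $O(|x|^{2/m})$ and third derivatives $O(|x|^{2/m-1})$. Hence $f\in C^{2,2/m}$.

Let $m=1$. The iteration reaches $\beta=1$. One more step shows that the derivatives of $f-|x|^2/2-P_3$ of order $j\le4$ are $O(|x|^{4-j}|\log|x||)$. Hence $f\in C^{3,\alpha}$ for all $\alpha<1$.
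\end{proof}

\subsection{The obstruction}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Here $m=1$. Suppose that $f$ is $C^4$ near $p$, and fix $y=p$. The Taylor polynomial of $f$ in $x$ is $|x|^2/2+P_3+P_4$, with $P_3$ as above and $P_4$ a quartic form. Comparing the terms of homogeneity two in \eqref{eq:fermi} gives
\begin{equation}\label{eq:four}
|x|^{-2}L_1P_4+Q=\langle Sx,x\rangle,
\end{equation}
where the function $Q$ depends only on $H$.

To remove $Q$, define $f^0$ near $x=0$ by $|x+f^0H|^2=2f^0$. This function is analytic by the implicit function theorem. Its level sets are circles whose centers move with constant velocity. So it solves \eqref{eq:fermi} exactly, with $S=0$ and no error term. Its cubic term is $P_3$, and so its quartic term $P_4^0$ satisfies \eqref{eq:four} with right side zero. Subtracting gives
\[
L_1(P_4-P_4^0)=|x|^2\langle Sx,x\rangle .
\]
By \eqref{eq:L1} with $m=1$, $d=4$ and $l=2$, the left side has no component of degree two on the unit circle. Hence $S$ is a multiple of the identity, which is the first claim.

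Finally, let $\Omega\subset\RR^3$ and $U\in C^4(\Omega)$. If $\cS$ is not a point, then by Theorem \ref{thm:reg} it is a closed curve of collapsing points. Along a curve, $\langle A,\nu\rangle$ vanishes for some unit normal $\nu$ at each point. By the first claim the curvature vanishes identically, which is impossible for a closed curve. So $\cS$ is a point, and it is spherical by (F5).
\end{proof}

\end{document}
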